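\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{The cone conjecture over finite fields,\\ for Frobenius split pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\P{\mathbf{P}}
\def\Fbar{\overline{\mathbf{F}}_p}
\def\O{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\qed{\ QED }
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

The cone conjecture predicts that the cones of divisors on a klt Calabi-Yau pair are rational polyhedral up to the action of a group. Totaro formulated it, extending conjectures of Morrison and Kawamata, in the paper where he gave counterexamples to Hilbert's fourteenth problem over finite fields \cite[Conjecture 8.1]{Totaro}. Those counterexamples come from rational varieties on which an infinite group moves one exceptional divisor to infinitely many others. The conjecture says that, on a klt Calabi-Yau pair, a group is always responsible for such behavior.

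Over the complex numbers, the conjecture holds for surfaces \cite{Totaro2}. F.~Xu recently proved it for rationally connected pairs, assuming the existence of good minimal models \cite{Xu}. That is the result closest to ours. Its proof uses the minimal model program, Birkar's boundedness theorems, and a constructibility theorem of Serebrennikov \cite{Ser}. In characteristic $p$, the cases known to us are classes of surfaces, abelian varieties, and special families; see \cite{BMS}.

We prove the effective cone version of the conjecture \cite{GLSW} over finite fields, in every dimension and every characteristic, for separably rationally connected pairs that are Frobenius split. The proof assumes neither resolution of singularities nor the minimal model program.

Let $q$ be a power of $p$. A splitting of the $q$th power map of $\O_X$, for a normal projective variety $X$, determines a $\Q$-divisor $\Delta\geq 0$ with $(q-1)(K_X+\Delta)\sim 0$ \cite{SS}. We call $(X,\Delta)$ a {\it split Calabi-Yau pair} of level $q$. Write $\PsAut(X,\Delta)$ for the group of birational self-maps that are isomorphisms in codimension one and preserve $\Delta$.

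\begin{theorem}
\label{main}
Let $(X,\Delta)$ be a $\Q$-factorial klt split Calabi-Yau pair over $\Fbar$. Suppose that the smooth locus of $X$ contains a very free rational curve. Then $\PsAut(X,\Delta)$ has a rational polyhedral fundamental domain on the effective cone $\Eff(X)$. Moreover, every pseudo-effective divisor on $X$ has a positive multiple that is linearly equivalent to an effective divisor.
\end{theorem}

This applies to varieties with semi-ample anticanonical bundle, the class that motivated Totaro's conjecture.

\begin{corollary}
\label{semiample}
Let $X$ be a smooth, projective, separably rationally connected, Frobenius split variety over $\Fbar$ with $-K_X$ semi-ample. Then Theorem \ref{main} applies to $X$, for a suitable $\Delta$. In particular, the extremal rays of $\Eff(X)$ form finitely many orbits under $\PsAut(X)$, and $\Eff(X)$ is rational polyhedral if and only if $\PsAut(X)$ acts on it through a finite group.
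\end{corollary}

In dimension 3, where good minimal models are available, we get the whole conjecture and an exact criterion for finite generation.

\begin{corollary}
\label{three}
In Theorem \ref{main}, suppose that $\dim X=3$ and $p>42$. Then $\Aut(X,\Delta)$ has a rational polyhedral fundamental domain on the effective nef cone, and $\PsAut(X,\Delta)$ has one on the effective movable cone. The variety $X$ has finitely many small $\Q$-factorial modifications up to isomorphism. Its total coordinate ring is finitely generated if and only if $\PsAut(X,\Delta)$ acts on $N^1(X)$ through a finite group.
\end{corollary}

The estimates in the proof are uniform. They give the following counterpart of the boundedness theorem \cite[Theorem 1.4]{Xu}.

\begin{theorem}
\label{finite}
Fix $n$, $q$, and a finite field $k$. Up to isomorphism in codimension one, there are only finitely many geometrically integral klt split Calabi-Yau pairs over $k$, of dimension $n$ and level $q$, whose smooth locus contains a very free rational curve over $\overline{k}$.
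\end{theorem}

The proof is a reduction theory for big divisors. A big divisor $M$ has $n$ widths, which measure how far its sections can vanish at the generic point. Divisors with bounded widths give only finitely many linear systems up to isomorphism, because the ground field is finite. A large gap between widths gives a rational fibration with bounded fibers and a very large base. The splitting descends to the base, and the boundary of the base pulls back to a divisor that is small compared to $M$. We subtract that divisor until one more width becomes bounded. The main point, which uses the klt assumption, is that the subtraction shrinks the fibers by at most a fixed factor (Lemma \ref{subtract}).

We do not treat non-split pairs, ground fields that are transcendental over $\mathbf{F}_p$, or the nef and movable cones in dimensions above 3.

\section{Splittings and valuations}

In sections 1--5, $k$ is any perfect field of characteristic $p$. We fix a geometrically integral klt split Calabi-Yau pair $(X,\Delta)$ over $k$, of dimension $n$ and level $q$, whose smooth locus contains a very free curve over $\overline k$. {\it Constants depend only on $n$, $q$ and the quantities named.}

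Put $E=k(X)$. Divisors are Weil divisors, and $H^0(M)=H^0(X,M)$ is viewed inside $E$. A product of additive subgroups of $E$ means the additive span of the products. The letters $P$ and $Q$ denote powers of $q$, with $P>1$. For a field $F$, we write $F^Q$ for its subfield of $Q$th powers.

A {\it splitting} of a field is an additive self-map $\phi$ with $\phi(f^qg)=f\phi(g)$ and $\phi(1)=1$. Our pair comes from a splitting $\phi$ of $E$ that preserves $\O_X$. For $Q=q^e$, let $\phi_Q$ be the $e$th iterate of $\phi$. Then
$$\phi_Q(H^0(QM))\subset H^0(M),$$
and the $E^Q$-bilinear form $\phi_Q(fg)^Q$ is nondegenerate. For a real valuation $v$, put
$$A(v)=\frac{1}{q-1}\sup\{v(f):\phi(f)=1\}\ \geq 0.$$
Thus $(q-1)A(v)$ is the supremum of $v(g)-qv(\phi(g))$ over $g\neq0$; compare \cite{Canton}.

We use the standard correspondence between splittings and boundaries \cite{SS}. Let $G$ be a prime divisor on a normal model of $E$, with local ring $O$ and uniformizer $\pi$. Then $A(G):=A(\ord_G)$ is the log discrepancy of $G$ with respect to $(X,\Delta)$, and
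\begin{equation}
\label{local}
\phi_Q(f)=\Phi\big(\pi^{(Q-1)(1-A(G))}f\big),
\end{equation}
where $\Phi(fg)^Q$ is a perfect pairing on the free $O^Q$-module $O$.

\begin{lemma}
\label{sep}
If a splitting $\phi$ of a field $L$ preserves a subfield $F$, then $L$ is separable over $F$.
\end{lemma}

{\bf Proof. }Let $a_1,\ldots,a_r\in F$ be linearly independent over $F^q$. By nondegeneracy on $F$, there are $b_j\in F$ with $\phi(a_ib_j)=\delta_{ij}$. Applying $\phi(b_j\,\cdot\,)$ to a relation $\sum a_if_i^q=0$ with $f_i\in L$ gives $f_j=0$. So $F$ and $L^q$ are linearly disjoint over $F^q$. \qed

The next lemma is a uniform version of the klt condition. It takes the place of a log resolution in a bounded family. The connection between Frobenius and Abhyankar valuations used in its proof goes back to Datta and Smith \cite{DS}.

\begin{lemma}
\label{uniform}
For each $C$ there is a positive integer $\Lambda$ with the following property. Let $F\supset k$ be a subfield of $E$, algebraically closed in $E$ and preserved by $\phi$. Let $U\subset E$ be an $F$-subspace of dimension at most $C$ that contains 1, a basis of $E$ over $E^q$, and the image of that basis under $\phi$. Suppose that $E=F(U)$, and that the projective $F$-variety defined by $U$ has degree at most $C$. Then for every valuation $v$ of $E$ trivial on $F$, of any rank, there is an $f\in E$ with $\phi(f)=1$ and
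$$|v(u)|\leq \Lambda v(f)\quad\text{for all nonzero }u\in U.$$
\end{lemma}

{\bf Proof. }Suppose not. A valuation takes finitely many values on $U$. So for each $i$ there are data $(E_i,\phi_i,F_i,U_i,v_i)$ as in the statement and a nonzero $u_i\in U_i$ with $|v_i(u_i)|>iv_i(f)$ whenever $\phi_i(f)=1$. We can assume that $E_i/F_i$ has constant transcendence degree $d$. Take nonprincipal ultraproducts $E^*,\phi,F^*,U^*,v^*,u$, and let $L=F^*(U^*)$.

Any $d+1$ elements of $U^*$ satisfy a polynomial relation of degree at most $C$ over $F^*$. So $L$ is a function field of transcendence degree $d$ over $F^*$. Since $[F^*:F^{*q}]=q^{n-d}$, we have $[L:L^q]=q^n$. The given bases therefore define a basis of $L$ over $L^q$, and so $\phi$ preserves $L$. The field $F^*$ is algebraically closed in $L$, and $L/F^*$ is separable by Lemma \ref{sep}.

The restriction of $v^*$ to $L$ is nontrivial and of finite rank. Let $v$ be its coarsening of rank 1. If $f\in L$ and $\phi(f)=1$, then $Nv(f)\leq|v(u)|$ for all positive integers $N$. Hence $A(v)=0$, which means that $v(\phi(g))\geq v(g)/q$ for all $g$. In particular $\phi$ induces a splitting of the residue field $\kappa$ of $v$. By Lemma \ref{sep}, $\kappa/F^*$ is separable.

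For $g\neq0$, the map $h\mapsto g\phi(h/g)^q$ is an $L^q$-linear projection onto $L^qg$ that does not decrease $v$. Splitting off one line at a time, we get a $v$-orthogonal basis of $L$ over $L^q$. Let $l$ be the rational rank of $v$ and $l'$ the transcendence degree of $\kappa/F^*$. Then
$$q^n=[v(L^\times):qv(L^\times)]\,[\kappa:\kappa^q]\leq q^l\,q^{n-d+l'}.$$
So $l+l'=d$, that is, $v$ is an Abhyankar valuation.

Knaf and Kuhlmann proved that an Abhyankar valuation with separable residue field is centered at a smooth point of codimension $l$ on some model. Moreover, any given finite set of nonzero elements of the valuation ring can be made monomial in regular parameters $t_1,\ldots,t_l$, up to units \cite[Theorem 1.1]{KK}. So we can assume that the $v(t_j)$ are linearly independent over $\Q$, and then $v$ is the monomial valuation with those weights.

Complete the $t_j$ to a $p$-basis of $L$ by lifting a $p$-basis of the residue field of the center. The monomials in this $p$-basis with exponents less than $q$ form a basis of $L$ over $L^q$. It is orthogonal for every monomial valuation $w$ with positive weights. Let $\phi_0$ be the splitting that kills all these monomials except 1, and write $\phi=\phi_0(g\,\cdot\,)$. Then $A(w)=-w(g)/(q-1)$. This nonnegative function of the weights is linear near $v$ and zero at $v$, so it vanishes near $v$. Taking rational weights gives a divisorial valuation $w$ of $L/F^*$ with $A(w)=0$.

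As before, the residue field of $w$ is separable over $F^*$. If $t$ is a uniformizer, then $\phi(t^{1-q}\,\cdot\,)$ preserves the valuation ring of $w$. So there is a smooth finitely generated $F^*$-algebra $R$ with fraction field $L$, in which $t$ is a nonunit and
$$\phi(t^{1-q}R)\subset R.$$

It remains to transfer this to the fields $E_i$. Write $R=R_0\otimes_SF^*$, with $S\subset F^*$ and $R_0\subset R$ finitely generated rings. We can assume that the fibers of $\Spec R_0\to\Spec S$ are smooth and geometrically integral of dimension $d$, and that $t$ is a nonzero nonunit on each. The inclusion $R_0\subset E^*$ comes from homomorphisms $R_0\to E_i$ taking $S$ into $F_i$, for almost all $i$.

The image $R_i$ of $R_0\otimes_SF_i$ has fraction field $E_i$, since a basis of $U^*$ consists of fractions from $R$. By dimension, $R_i\cong R_0\otimes_SF_i$. The displayed inclusion can be checked on finitely many generators of $R$ over $R^q$, so it holds for almost all $R_i$. By \eqref{local}, every component $G$ of $\{t=0\}\subset\Spec R_i$ then has $A(G)\leq0$. This contradicts the klt assumption. \qed

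\begin{lemma}
\label{extract}
For any normal projective model $Y$ of $E$, only finitely many exceptional divisors $G$ over $Y$ have $A(G)\leq1$.
\end{lemma}

{\bf Proof. }Suppose that $v_1,v_2,\ldots$ are the valuations of distinct such divisors. Lemma \ref{uniform}, with $F=k$ and $U$ large, shows that $v_i(f)$ is bounded for each $f\in E^\times$. So the $v_i$ converge along a nonprincipal ultrafilter to a $\Z$-valued valuation $v$ with $A(v)\leq1$. If $v$ is trivial, then almost all $v_i$ are centered in a smooth affine open subset of $Y$ where the boundary is zero. Then $A(v_i)\geq2$, a contradiction.

Otherwise, let $O$ be the discrete valuation ring of $v$, with residue field $\kappa$. Since $v(\phi(O))$ is bounded below, the pairing $\phi(fg)^q$ embeds $O$ in a finite $O^q$-module. So $O$ is free of rank $q^n$ over $O^q$, and $[\kappa:\kappa^q]=q^{n-1}$. Thus $\kappa$ has transcendence degree $n-1$, and $O$ is the local ring of a prime divisor $G$.

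Choose a smooth affine model on which $G=\{t=0\}$ is smooth and contains the support of the boundary. Almost all $v_i$ are centered at proper subvarieties of $G$. For these, $A(v_i)\geq1+A(G)v_i(t)>1$, again a contradiction. \qed

\section{The widths of a big divisor}

The invariants in this section are variants of the successive minima of Ambro and Ito \cite{AI}. They are defined through generic infinitesimal Okounkov bodies, as in the work of Fulger and Lozovanu \cite{FL}. Producing jets with the trace of Frobenius is a method of Musta\c{t}\u{a} and Schwede \cite{MS}.

Let $(\O,\m)$ be the local ring of $E\otimes_kE$ at the diagonal. A separating transcendence basis $z_1,\ldots,z_n$ of $E$ gives regular parameters $\xi_i=1\otimes z_i-z_i\otimes1$. Fix a monomial order that refines the degree. For nonzero $s\in\O$, let $\nu(s)\in\Z_{\geq0}^n$ be the smallest exponent in the initial form of $s$.

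Let $\Sigma(M)$ be the set of values of $\nu$ on $E\otimes H^0(M)$. It has $h^0(M)$ elements, and it depends only on the linear equivalence class of $M$. Also $\Sigma(M)+\Sigma(M')\subset\Sigma(M+M')$. For $M$ big, define the {\it widths}
$$w_i(M)=\sup\{a_i/j: j\geq1,\ a\in\Sigma(jM)\}.$$
They are finite, positive and homogeneous in $M$, and they do not decrease when an effective $\Q$-divisor is added. Clearly
\begin{equation}
\label{box}
h^0(jM)\leq\prod_i(jw_i(M)+1).
\end{equation}

The Hasse derivatives $\partial_z^{[h]}\otimes1$ preserve $E\otimes H^0(M)$. On $\widehat\O=(1\otimes E)[[\xi]]$ they act as $\pm\partial_\xi^{[h]}$. Let $e_1,\ldots,e_n$ be the standard basis of $\Z^n$. For $h=a-a_ie_i$ the binomial coefficient $\binom ah$ is 1. Therefore
\begin{equation}
\label{axis}
a\in\Sigma(M)\quad\text{implies}\quad a_ie_i\in\Sigma(M).
\end{equation}

\begin{lemma}
\label{jets}
If $a\in\Z^n_{\geq0}$ and $\sum(a_i+1)/w_i(M)<1$, then $a\in\Sigma(M)$.
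\end{lemma}

{\bf Proof. }By \eqref{axis}, there are $j$ and positive integers $c_i$ with $c_ie_i\in\Sigma(jM)$ and $j\sum(a_i+1)/c_i<1$. Since $M$ is big, $\Sigma(j'M)$ contains all lattice points of $\prod[0,c_i]$ for every large $j'$. Hence $\Sigma(QM)$ contains $b=Qa+(Q-1,\ldots,Q-1)$ for $Q$ large.

Extend the first factor $E$ to its algebraic closure. This does not change $\Sigma(M)$, and $\phi_Q$ extends semilinearly. On power series in $\xi$, it is multiplication by a unit followed by the operator
$$\sum_h c_h\xi^h\mapsto\sum_h c_{Qh+(Q-1,\ldots,Q-1)}^{1/Q}\,\xi^h.$$
So it takes a section of $QM$ with $\nu=b$ to a section of $M$ with $\nu=a$. \qed

Call $M$ {\it wide} if it is big and all its widths are at least $4n$. For $M$ wide,
\begin{equation}
\label{half}
a\in\Sigma(M)\quad\text{whenever}\quad\sum a_i/w_i(M)\leq1/2.
\end{equation}
In particular $M$ is linearly equivalent to an effective divisor. If $M\geq0$, then $H^0(M)$ contains a separating transcendence basis, and so $H^0(nQM)$ spans $E$ over $E^Q$.

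\section{A gap between the widths gives a fibration}

Let $F\supset k$ be a subfield that is algebraically closed in $E$. Say that $M$ is {\it $C$-bounded over $F$} if
$$\dim_F FH^0(jM)\leq Cj^n\quad\text{for all }j\geq1.$$
This property passes to any $M'$ such that $M-M'$ is linearly equivalent to an effective divisor.

In characteristic zero, fibrations arise from small Seshadri constants by differentiating in the parameter \cite{EKL, Nakamaye, HwK}. We follow that method. The extra work is to bound inseparability, which we do with Lemma \ref{jets}.

\begin{lemma}
\label{gap}
For each $B$ there are $C$ and $T$ with the following property. Let $M$ be wide, with $d<n$ widths at most $B$ and the other $m=n-d$ widths at least $T$. Then $M$ is $C$-bounded over some subfield $F$ of transcendence degree $m$.
\end{lemma}

{\bf Proof. }If $d=0$, take $F=E$. Otherwise, assume $M\geq0$ and number the widths so that $w_1\geq\cdots\geq w_n$. Fix an integer $t>n!B$, and put $l=t^m$ and $T=2(t+tl)$. Let $\mathfrak b\subset\O$ be the ideal generated by the elements of $E\otimes H^0(jM)$ of order at least $jt$, for all $j\geq1$.

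We first show that $\mathfrak b$ has height at most $m$, by a volume comparison as in \cite{AI}. Suppose not, and let $\epsilon>0$ be small. For $j$ sufficiently divisible, \eqref{axis} shows that the sections of $jM$ of order at least $j(w_i-\epsilon)$ generate an ideal of height at least $i$. Those of order at least $jt$ generate an ideal of height at least $m+1$. By prime avoidance, there is a system of parameters $f_1,\ldots,f_n\in E\otimes H^0(jM)$ with
$$\ord f_{m+1}\geq jt,\qquad \ord f_i\geq j(w_i-\epsilon)\quad(i\neq m+1).$$
The ring $\widehat\O$ is free over $E[[f_1,\ldots,f_n]]$, of rank $r\geq\prod\ord f_i$. It has a basis in $E\otimes H^0(j'M)$ for some $j'$. So $h^0((j'+Nj)M)\geq r\binom{N+n}{n}$ for all $N$. Comparing with \eqref{box} and letting $\epsilon\to0$ gives $t\leq n!\,w_{m+1}\leq n!B$, a contradiction.

By \eqref{half}, there are $s_1,\ldots,s_m\in E\otimes H^0(M)$ with $\nu(s_i)=te_i$. Their initial forms are a regular sequence, so $\O/(s_1,\ldots,s_m)$ has dimension $d$ and multiplicity $l$. Hence $\mathfrak b$ lies in a prime $\p$ of height exactly $m$.

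Extend either one of the two factors $E$ to its algebraic closure, obtaining a regular local ring $\overline\O$. For every prime $\overline\p$ over $\p$, the multiplicity bound gives
\begin{equation}
\label{length}
\text{length}\big(\overline\O_{\overline\p}/\p\overline\O_{\overline\p}\big)\leq l.
\end{equation}
Choose $s_1',\ldots,s_m'\in E\otimes H^0(M)$ with $\nu(s_i')=(t+tl)e_i$. Their Hasse derivatives of order at most $tl$ in the first factor lie in $\mathfrak b$. So, after extending the second factor, $s_i'\in\overline\p^{\,tl}\overline\O_{\overline\p}$. By \eqref{length} and faithful flatness, $s_i'\in\p^t\O_\p$. Also, $\p$ is a minimal prime of $(s_1',\ldots,s_m')$.

Regard the first factor as the ground field. Then $\p$ defines a $d$-dimensional subvariety $Z\subset X_E$ through the tautological rational point. Let $\Omega\supset k$ be a universal domain. A point $y\in X(\Omega)$ generic over $k$ embeds $E$ in $\Omega$, and so gives a closed set $Z(y)\subset X_\Omega$. All components of $Z(y)$ contain $y$.

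Let $x$ be a generic point over $\overline{k(y)}$ of a component $Z'$ of $Z(y)$. It specializes to $y$, so it is also generic in $X$ over $k$. The sections $s_i'(y,\cdot)$ have order at least $t$ at $x$. By the definition of $\mathfrak b$, they vanish on $Z(x)$. But near $x$ their common zero set is $Z'$. Therefore $Z(x)=Z'$. It follows that $Z$ is geometrically irreducible and $Z(x)=Z(y)$.

By \eqref{length} for the first factor, $Z$ has geometric multiplicity at most $l$. If a variety is not geometrically reduced, then it becomes nonreduced over the field of $p$th roots of its ground field, and passing to the reduced scheme lowers the geometric multiplicity. So the smallest field of definition $F_0\supset k$ of the reduced variety $Z(x)=Z(y)$ lies in both $k(x)^{1/p^l}$ and $k(y)^{1/p^l}$. Hence $x$ is a generic point of $Z(x)$ over $F_0$, and $F_0$ has transcendence degree $m$.

Identify $E$ with $k(x)$. Let $F$ be the algebraic closure of $F_0^{p^l}$ in $E$, and put $F_1=F^{1/p^l}\supset F_0$. Then $\dim_{F_1}F_1H^0(jM)$ is the rank of the restriction map from $\Omega\otimes H^0(jM)$ to $Z(x)$. This rank is at most $(jt)^n$, because sections of order at least $jt$ at $x$ vanish on $Z(x)$. Since $[F_1:F]=p^{lm}$, we can take $C=p^{lm}t^n$. \qed

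\section{The boundary of the base}

Let $F\supset k$ be algebraically closed in $E$, of transcendence degree $m$. Say that $M$ has {\it type $(C,T)$} over $F$ if it is wide and $C$-bounded over $F$, and at least $m$ of its widths are at least $T$. For a power $Q$ of $P$, write $[Q]=(Q-1)/(P-1)$.

\begin{lemma}
\label{line}
Given $C$ and $P$, the following holds for $T$ large. If $M$ has type $(C,T)$ over $F$, then there is an $a\in E^\times$ such that
$$Fa^{[Q]}\subset F^QH^0\big([Q](n+1)M\big)\quad\text{for every power $Q$ of $P$.}$$
\end{lemma}

{\bf Proof. }We can assume $M\geq0$. Put $U_Q=F^QH^0(M)$ and $\delta(Q)=Q^{-m}\dim_{F^Q}U_Q$. Then $\delta$ is nonincreasing and $\delta(1)\leq C$.

If $Q\leq T/2n$, then by \eqref{half} the set $\Sigma(M)$ has at least $Q^m$ points in $[0,Q)^n$. So the image of $E\otimes H^0(M)$ in $\O/(\xi_1^Q,\ldots,\xi_n^Q)$ has dimension at least $Q^m$. In that quotient, $1\otimes f^Q=f^Q\otimes1$ for all $f\in E$. Therefore $\delta(Q)\geq1$.

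For $T$ large, it follows that some $Q$ has $\delta(Q)\geq1$ and $\delta(Q)-\delta(PQ)<P^{-m}$. Let $c_1,\ldots,c_{P^m}$ be a basis of $F^Q$ over $F^{PQ}$. Over $F^{PQ}$, the space $U_Q$ has dimension at least $(PQ)^m$, and each subspace $c_i^{-1}U_{PQ}$ has codimension less than $Q^m$. So these subspaces share a nonzero element $a_1$. That is, $F^Qa_1\subset U_{PQ}$.

Choose $b\in H^0(nQM)$ with $a:=\phi_Q(ba_1)\neq0$. Applying $\phi_Q(b\,\cdot\,)$ gives $Fa\subset F^PH^0((n+1)M)$. The general case follows by induction, using the $Q$th power of this inclusion and the identity $[PQ]=[Q]+Q$. \qed

\begin{lemma}
\label{stable}
Given $C$, the following holds for $T$ large. If $M\geq0$ has type $(C,T)$ over $F$, then $\phi$ preserves $F$, and $H^0(jM)$ generates $E$ over $F$ for $j\geq2n+2$. If $m>0$, the projective $F$-variety defined by $FH^0(jM)$ has degree at most $C(nj+n+2)^n$ for those $j$.
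\end{lemma}

{\bf Proof. }Take $P=q^l$ with $l\geq C(n+1)^n$, and take $a$ as in Lemma \ref{line}. Put $M_1=(n+1)M$ and
$$J_Q=\phi_Q\big(aFH^0((Q-1)M_1)\big).$$
Then $a\in J_1$, and $J_Q\subset FH^0(M_1)$ for $Q\leq P$. Let $c\in F$ and $g=\phi(c)$. If $h=\phi_Q(ar)\in J_Q$ with $Q<P$, then
$$gh=\phi(ch^q)=\phi_{qQ}\big(ac^Qh^{(q-1)Q}r\big)\in J_{qQ}.$$
So $a,ga,\ldots,g^la$ lie in $FH^0(M_1)$, which has dimension at most $l$. Thus $g$ is algebraic over $F$, and so $g\in F$.

Next, put $d=n-m$. Suppose that $s_0,\ldots,s_d\in FH^0(jM)$ and that the $u_i=s_i/s_0$ form a transcendence basis of $E/F$. Let $L=F(u_1,\ldots,u_d)$. For a large power $Q$ of $P$, we have $E=LH^0(QM)$. The field $L$ is spanned over $L^Q$ by the products of elements of $F$ with monomials in the $u_i$ with exponents less than $Q$. Multiplying by $s_0^{dQ}a^{[Q]}$ and using Lemma \ref{line}, we get $E=L^QH^0(Q(dj+n+2)M)$. Applying $\phi_Q$ gives
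$$E=LH^0((dj+n+2)M).$$
For $j=1$ this proves the statement about generators. For any $j$ it bounds $[E:L]$. When $F$ is infinite and the $s_i$ are general, $[E:L]$ is the degree in question. \qed

Suppose now that $m>0$ and that $\phi$ preserves $F$. Write $A_F$ for log discrepancies with respect to $\phi|_F$. Let $G$ be a prime divisor on $X$. The ring $O=\O_{X,G}\cap F$ is either $F$ or the local ring of a prime divisor $G'$ on a model of $F$, with uniformizer $\pi$. Put $d_G=0$ in the first case, and
$$d_G=(q-1)(1-A_F(G'))\ord_G(\pi)$$
in the second. This is a nonnegative integer, because $\phi$ preserves $O$. Define
$$D_F=\sum_G d_GG.$$
It depends only on $F$. For example, $D_E=(q-1)\Delta$.

\begin{lemma}
\label{small}
For each $C$ there is an integer $r_0$ such that, given $P$, the following holds for $T$ large. If $M$ has type $(C,T)$ over $F$ and $m>0$, then $D_F$ is a nonzero effective divisor, and
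$$P^m\Big(2r_0M-\frac{P-1}{q-1}D_F\Big)$$
is linearly equivalent to an effective divisor.
\end{lemma}

{\bf Proof. }Assume $M\geq0$, and put $V=H^0((2n+2)M)$. By Lemmas \ref{sep} and \ref{stable}, the projective $F$-variety defined by $FV$ is geometrically integral. Its degree is less than some power $Q$ of $q$ that depends only on $C$.

Elements $s_i\in V$ that are linearly independent over $F$ remain so over $FE^Q$. Indeed, a relation $\sum c_is_i=0$ over $FE^Q$ would give a nonzero element $\sum c_i\otimes s_i$ of $E\otimes_FE$ in the $Q$th power of the ideal of the diagonal. That would be a hyperplane section with multiplicity at least $Q$ at a smooth point, which the degree bound forbids. Since $E/F$ is separable, it follows that elements of $FV$ that are independent over $F^Q$ are independent over $E^Q$.

Choose a basis $s_1,\ldots,s_r\in V$ of $F^QV$ over $F^Q$. Then $r\leq Q^n$. For $s\in F^QV$, write $s=\sum\lambda_i(s)^Qs_i$ with $\lambda_i(s)\in F$. Choose $b_1,\ldots,b_r\in H^0(nQM)$ with $\theta:=\det(\phi_Q(b_js_i))\neq0$. For $s\in V$, we have
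$$\phi_Q(b_js)=\sum_i\lambda_i(s)\phi_Q(b_js_i),$$
and all the values of $\phi_Q$ here lie in $H^0((3n+2)M)$. By Cramer's rule, $\theta\lambda_i(V)\subset H^0(r_0M)$, where $r_0=(3n+2)Q^n$.

By Lemma \ref{line} with $PQ$ in place of $P$, there is an $a\neq0$ with $F^Qa\subset F^{PQ}V$. Choose $i$ with $\lambda_i(a)\neq0$. Then $F=F^P\lambda_i(V)$. So $\lambda_i(V)$ contains a basis $u_1,\ldots,u_N$ of $F$ over $F^P$, where $N=P^m$. Let $\eta=\det(\phi_P(u_ju_l)^P)\in F^\times$.

Let $G$ be a prime divisor on $X$ with $O=\O_{X,G}\cap F\neq F$, and suppose that all the $u_j$ lie in $\pi^bO$. Multiplication by $\pi$ on $F$ has determinant $\pi^N$ over $F^P$. So \eqref{local}, applied to $F$, gives
$$\ord_{G'}\eta\geq N\big(2b+(P-1)(1-A_F(G'))\big).$$
Hence
$$\ord_G\eta\geq N\Big(2\min_j\ord_Gu_j+\frac{P-1}{q-1}d_G\Big).$$
This is trivially true when $O=F$. It shows that $D_F$ is a finite sum, and that $\eta\theta^{2N}$ is a section of the divisor in the statement.

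Finally, $\phi|_F$ corresponds to a nonzero element of $(\Omega^m_{F/k})^{\otimes(1-q)}$. If $D_F=0$, then the inverse of that element is regular on all the rings $O$. So it pulls back to a section of $(\Omega_X^m)^{\otimes(q-1)}$ on the smooth locus of $X$. The section is nonzero because $E/F$ is separable. But it vanishes on every very free curve in the smooth locus, and those curves are dense. So $D_F\neq0$. \qed

\section{Subtracting the boundary of the base}

\begin{lemma}
\label{subtract}
For all $B$ and $C$ there are positive integers $c$ and $T$ with the following property. Let $M$ have type $(C,T)$ over a subfield $F\neq k$, and let $t\geq0$ be an integer such that $M'=M-tD_F$ also has type $(C,T)$. Then
$$w_i(M'+cD_F)\geq w_i(M)/9\quad\text{for every $i$ with }w_i(M)\leq B.$$
\end{lemma}

The point is that $c$ does not depend on $t$.

{\bf Proof. }Assume $M\geq0$, and put $D=D_F$ and $V=H^0(M)$. Fix a $k$-basis $S$ of $V$. By Lemma \ref{stable}, Lemma \ref{uniform} applies to $U=FH^0(2nqM)$ and gives a number $\Lambda$ depending only on $C$. Put $c=(n+2)(q-1)\Lambda$. Choose $P$ with $P-1\geq\max(c,(n+1)B)$, and then take $T$ large. Let $a$ be given by Lemma \ref{line} for $M'$. Then $a\in U$, since $M'\leq M$.

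The Zariski-Riemann space of $E/F$ is quasi-compact. So, by Lemma \ref{uniform}, there are finitely many elements $f_j$ with $\phi(f_j)=1$ such that
\begin{equation}
\label{izumi}
v(a/s^{n+1})\leq(n+2)\Lambda\max_jv(f_j)
\end{equation}
for all $s\in S$ and all valuations $v$ of $E$ trivial on $F$.

Consider the bigraded ring
$$R=\bigoplus_{j\geq0,\ i\in\Z}FH^0(jM'+iD)\,\tau^j\sigma^i\ \subset\ E[\tau,\sigma^{\pm1}].$$
It contains $\sigma$, the element $\alpha=a\tau^{n+1}$, and the elements $s\tau\sigma^t$ for $s\in S$. Let $h\in E[\tau,\sigma^{\pm1}]$ be homogeneous, let $\phi(f)=1$, and let $Q$ be a power of $P$. We claim that
\begin{equation}
\label{root}
h^Qf^{(Q-1)/(q-1)}\in\alpha^{[Q]}R\quad\text{implies}\quad h\in R.
\end{equation}
Indeed, write $h=h_0\tau^j\sigma^i$. By Lemma \ref{line}, the hypothesis puts $h_0^Qf^{(Q-1)/(q-1)}$ in $F^QH^0(Q(jM'+iD))$. The image of that element under $\phi_Q$ is $h_0$.

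For $h\in R[\sigma^{-1}]$, define
$$o(h)=\sup\{i:h\in\sigma^iR\},\qquad\mu(h)=\lim_{N\to\infty}o(h^N)/N.$$
Since $D$ is effective and nonzero, $\mu$ is finite on nonzero homogeneous elements. The spectral radius formula \cite[Theorem 1.3.1]{Berkovich} says that $\mu(h)$ is the minimum of $v(h)$ over all semivaluations $v:R[\sigma^{-1}]\to\R\cup\{\infty\}$ with $v\geq o$. Each such $v$ is trivial on $F$ and has $v(\sigma)=1$.

Choose nonzero homogeneous elements $h_1,\ldots,h_r\in R$ that include $\sigma$, $\alpha$ and the $s\tau\sigma^t$, and that generate a multiplicative group $\mathcal G$ containing the $f_j$. This is possible because $M'$ is big. For $b\in\Z^r$ write $h^b=\prod h_i^{b_i}$. Let $\mathcal V\subset\R_{\geq0}^r$ be the closure of the set of finite vectors $(v(h_1),\ldots,v(h_r))$, for $v$ as above. Each $\ell\in\mathcal V$ defines a homomorphism $\mathcal G\to\R$.

These homomorphisms satisfy \eqref{izumi}. To see this for a semivaluation $v$, choose a valuation ring that dominates the localization of $R[\sigma^{-1}]$ at $v^{-1}(\infty)$. Extend $v$ to its residue field, and form the composite valuation. It induces the same ordering on $\mathcal G$ as $v$ does. The inequality then passes to the closure.

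For $b\in\R_{>0}^r$, put $\mu(b)=\min_{\ell\in\mathcal V}\ell\cdot b$. This function is concave and homogeneous, and it equals $\mu(h^b)$ for integral $b$. Write $f_j=h^{b_j}$ and $\alpha=h^{b'}$ with $b_j,b'\in\Z^r$, and put $g_j=b_j/(q-1)-b'/(P-1)$. We claim that
\begin{equation}
\label{step}
\mu(b+g_j)\leq\mu(b)+1\quad\text{if $b\in\Z^r_{>0}$ and }b+g_j\in\R_{>0}^r.
\end{equation}
Indeed, let $i$ be the largest integer less than $\mu(b+g_j)$. The element $h^{Qb+(Q-1)g_j}$ is a large power of a fixed monomial on the ray of $b+g_j$, times a monomial with bounded nonnegative exponents. So it lies in $\sigma^{Qi}R$ for large powers $Q$ of $P$. By \eqref{root}, $h^b\sigma^{-i}\in R$. This proves \eqref{step}.

Let $\ell\in\mathcal V$ be the gradient of $\mu$ at a point $b_0$ where $\mu$ is differentiable. Take integral points $b$ going to infinity at bounded distance from the ray of $b_0$. A minimizer $\ell'\in\mathcal V$ at $b+g_j$ satisfies
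$$\ell'\cdot g_j\leq\mu(b+g_j)-\mu(b)\leq1,$$
and these minimizers converge to $\ell$. Thus $\ell(f_j)\leq(q-1)(1+\ell(\alpha)/(P-1))$ for all $j$. By \eqref{izumi},
$$\ell(\alpha)-(n+1)\ell(s\tau)\leq c\Big(1+\frac{\ell(\alpha)}{P-1}\Big)\leq c+\ell(\alpha).$$
So $\ell(s\tau\sigma^c)\geq0$ for all $s\in S$. Points of differentiability are dense. Hence, with $h=\sigma h_1\cdots h_r$, we have
$$\mu\big(h\,s_1\cdots s_N\,\tau^N\sigma^{cN}\big)\geq1\quad\text{for all $N$ and all }s_1,\ldots,s_N\in S.$$

Put $M''=M'+cD$, and write $h=h_0\tau^{j_0}\sigma^{i_0}$. Fix $N$ such that $NM''-j_0M'-i_0D$ is linearly equivalent to an effective divisor. For this $N$ there are finitely many elements in the last display. So every product of $L$ of them lies in $R$, once $L$ is large. Writing $V^{NL}$ for the span of products of $NL$ elements of $V$, we get $\gamma_LV^{NL}\subset FH^0(2NLM'')$ for some $\gamma_L\in E^\times$. By Lemma \ref{line},
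$$a^{[Q]}\gamma_LV^{NL}\subset F^QH^0\big((2NL+(n+1)[Q])M''\big).$$

Now suppose that $w_i(M)\leq B$, and put $\beta=\lfloor w_i(M)/2\rfloor\geq w_i(M)/3$. By \eqref{half}, some $s\in E\otimes V$ has $\nu(s)=\beta e_i$. Apply the last inclusion to $s^{NL}$. Modulo $\m^Q$, the coefficients in $F^Q$ can be moved to the first factor of $E\otimes E$. Therefore
$$NL\beta e_i\in\Sigma\big((2NL+(n+1)[Q])M''\big)\quad\text{if }NL\beta<Q.$$
Take $L$ as large as this allows and let $Q\to\infty$. We obtain
$$w_i(M'')\geq\frac{\beta}{2+(n+1)\beta/(P-1)}\geq\frac\beta3\geq\frac{w_i(M)}9.$$
\qed

\section{Reduction theory, and the proofs of the theorems}

The first step works over any perfect field $k$.

\begin{theorem}
\label{reduce}
There is a number $B$, depending only on $n$ and $q$, with the following property. For every big divisor $M$ on $X$, there is a wide divisor $H\geq0$ such that:

(1) All the widths of $H$ are at most $B$.

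(2) The space $H^0(H)$ generates $E$. It contains a basis of $E$ over $E^q$ and the image of that basis under $\phi$.

(3) A positive multiple of $M$ is linearly equivalent to an effective divisor, each of whose components lies in some member of $|H|$.
\end{theorem}

{\bf Proof. }We first choose constants, for $d=0,\ldots,n-1$ in turn, starting from $B_0=72n$. Let $C_d$ be given by Lemma \ref{gap} for the bound $9^nB_d$. Let $c_d$ be given by Lemma \ref{subtract} for $B_d$ and $C_d$. With $r_0$ as in Lemma \ref{small} for $C_d$, choose $P$ with $(P-1)/(q-1)\geq4r_0(c_d+1)$. Choose $T_d\geq B_d$ large enough for these three lemmas, and put $B_{d+1}=18T_d$.

We construct big divisors $M_0,\ldots,M_n$ and sets of indices $I_0\subset\cdots\subset I_n$ with $|I_d|=d$. All widths of $M_d$ will be at least $72n$, and $w_i(M_d)\leq B_d$ for $i\in I_d$. Let $M_0$ be a large multiple of $M$. Given $M_d$, if some $j\notin I_d$ has $w_j(M_d)<2T_d$, put $M_{d+1}=M_d$ and add $j$ to $I_d$.

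Otherwise, call $d$ {\it active}. By Lemma \ref{gap}, $9^nM_d$ is $C_d$-bounded over a field $F_d$ of transcendence degree $n-d$. Put $D_d=D_{F_d}$. Call an integer $t\geq0$ {\it good} if $N_t=M_d-tD_d$ is big and
$$w_i(N_t)\geq w_i(M_d)/9\quad(i\in I_d),\qquad w_j(N_t)\geq T_d\quad(j\notin I_d).$$
Zero is good. Since $D_d$ is effective and nonzero, there is a largest good $t$.

Suppose that $w_j(N_t)\geq2T_d$ for all $j\notin I_d$. By Lemma \ref{small}, $N_t-2(c_d+1)D_d$ is $\Q$-linearly equivalent to an effective divisor. So $M'=N_t-(c_d+1)D_d$ is big, and its widths are at least half those of $N_t$. Thus $M'$ has type $(C_d,T_d)$ over $F_d$. Since $N_{t+1}=M'+c_dD_d$, Lemma \ref{subtract} shows that $t+1$ is good. This is a contradiction.

So some $j\notin I_d$ has $w_j(N_t)<2T_d$. Put $M_{d+1}=9N_t$ and add $j$ to $I_d$. This completes the construction.

In passing from $M_e$ to $M_{e+1}$, each width either does not decrease or ends up at least $9T_e$. So if $d$ is active, then $w_j(M_n)\geq T_d$ for all $j\notin I_d$. Also $9^nM_d-M_n$ is linearly equivalent to an effective divisor. Thus $M_n$ has type $(C_d,T_d)$ over $F_d$.

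By Lemma \ref{small}, there is a constant $N\geq2nq$ such that $NM_n-D_d$ is linearly equivalent to an effective divisor for every active $d$. Let $H$ be $N$ times an effective divisor linearly equivalent to $M_n$. Then (1) is clear, and (2) follows from Lemma \ref{stable} with $F=k$ and the remark after \eqref{half}. For (3), note that a positive multiple of $M_0$ is the sum of $M_n$ and nonnegative multiples of the $D_d$. \qed

{\bf Proof of Theorem \ref{finite}. }Now let $k$ be finite. For $H$ as in Theorem \ref{reduce}, put $V=H^0(H)$ and $V'=H^0(nH)$. By \eqref{box}, the dimension of $V'$ and the degree of the projective variety defined by $V'$ are bounded. There are only finitely many such varieties over $k$. By (2), $\phi$ is determined by finitely many elements of the finite set $V$. So the quadruples $(E,\phi,V,V')$ fall into finitely many isomorphism classes, even as $X$ varies.

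We must recover $X$ from the quadruple, up to finite ambiguity. Let $Y$ be the normalization of the projective variety defined by $V$. Let $\Xi$ be the set of divisorial valuations consisting of:

(a) the exceptional divisors $G$ over $Y$ with $A(G)\leq1$;

(b) the prime divisors $G$ on $Y$ with $A(G)\neq1$;

(c) the zeros and poles on $Y$ of the nonzero elements of $V'$.

\noindent This set depends only on the quadruple, and it is finite by Lemma \ref{extract}. Every prime divisor on $X$ has $A\leq1$, so it is either in $\Xi$ or a divisor on $Y$. We claim that, conversely, every prime divisor $G\notin\Xi$ on $Y$ is a divisor on $X-H$.

Suppose not. Let $R_0$ be the normalization of $k[V]$. It is contained in $\O(X-H)=\bigcup H^0(jH)$, and $G$ meets the open subset $\Spec R_0$ of $Y$. Take $g\in E$ with a simple pole along $G$ and no other pole on $\Spec R_0$. The poles of $g$ on $X-H$ have centers of codimension at least 2 in $\Spec R_0$. After multiplying by an element of $R_0$ that vanishes to high order on those centers but not on $G$, we can assume that $g\in\O(X-H)$.

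Let $O=\O_{Y,G}$, with uniformizer $\pi$. Choose $u_1,\ldots,u_{n-1}\in V$ that are algebraically independent on $G$. For $Q$ large, the elements of $gR_0\cap H^0(QH)$ span $\pi^{-1}O/O$ over $k(u_1,\ldots,u_{n-1})$. Since $A(G)=1$, formula \eqref{local} shows that $\phi_Q$ maps $\pi^{-1}O/O$ onto itself. So $\phi_Q(u^bh)$ has a pole along $G$, for some $h\in H^0(QH)$ and some monomial $u^b$ with exponents less than $Q$. But $\phi_Q(u^bh)\in V'$, contradicting (c). The claim is proved.

Thus the set of prime divisors of $X$ is determined by the quadruple together with the subset $\Xi_X\subset\Xi$ of divisors that lie on $X$. The data $(E,\phi,V,V',\Xi_X)$ have finitely many isomorphism classes. An isomorphism between two such data is an isomorphism of pairs in codimension one. \qed

{\bf Proof of Theorem \ref{main}. }Over $\Fbar$, numerically trivial line bundles are torsion. So $N^1(X)$ is the class group tensored with $\R$, and $\Gamma=\PsAut(X,\Delta)$ preserves the lattice of Weil divisor classes. Choose a finite field $k$ over which $X$, $\phi$, and a set of divisors spanning $N^1(X)$ are defined.

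In the proof just given, the claim and (c) show that every member of $|H|$ over $k$ is supported on $\Xi_X$. The sets $\Xi_X$ that arise from big divisors on our fixed $X$ form finitely many $\Gamma$-orbits. Choose one set from each orbit, and let $\Pi\subset\Eff(X)$ be the rational polyhedral cone spanned by all their elements. By Theorem \ref{reduce}(3), $\Gamma\Pi$ contains every rational big class.

We now use two results of Looijenga. Let $\mathcal C$ be an open convex cone whose closure contains no line, let $\mathcal C^+$ be the convex hull of the rational points of its closure, and let $\Gamma$ preserve $\mathcal C$ and a lattice.

First, for polyhedral cones $\Pi,\Pi'\subset\mathcal C^+$, there are only finitely many distinct sets $\gamma\Pi\cap\Pi'$ \cite[Theorem 3.8]{Looijenga}. Second, if $\Pi\subset\mathcal C^+$ is polyhedral and $\Gamma\Pi\supset\mathcal C$, then $\Gamma\Pi=\mathcal C^+$ and $\Gamma$ has a rational polyhedral fundamental domain on $\mathcal C^+$ \cite[4.1, 4.14, 4.15]{Looijenga}; see also \cite[section 3.1]{GLSW}.

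Take $\mathcal C$ to be the big cone. By the first result, $\Gamma\Pi$ meets each rational polyhedral cone $\Pi'\subset\mathcal C\cup\{0\}$ in a closed set. That set contains all rational points of $\Pi'$, and so $\Gamma\Pi\supset\mathcal C$. By the second result,
$$\mathcal C^+=\Gamma\Pi\subset\Eff(X)\subset\mathcal C^+.$$
This gives both statements of the theorem. \qed

\section{Semi-ample anticanonical bundles, and 3-folds}

{\bf Proof of Corollary \ref{semiample}. }We need a splitting whose boundary is klt. For each $q$, the divisors of splittings form a nonempty open subset of $|(1-q)K_X|$. The divisors with multiplicity less than $q-1$ at every point form another open subset. A boundary with multiplicity less than 1 everywhere on a smooth variety is klt. So it suffices to show that the second subset is nonempty for some $q$.

Let $|-rK_X|$ be basepoint-free, and let $D_0\in|(1-p)K_X|$. Write $q-1=(p-1)(ra+b)$ with $0\leq b<r$. Add $bD_0$ to a sum of $(p-1)a$ general members of $|-rK_X|$. At most $n$ of those members pass through any point. So the multiplicity of the sum is bounded independently of $q$, and any large $q$ will do.

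Every extremal ray of $\Eff(X)$ is a translate of an extremal ray of the fundamental domain. If the group acts through a finite group, then $\Eff(X)$ is a finite union of rational polyhedral cones, hence rational polyhedral. Conversely, a group of lattice automorphisms that preserves a strictly convex rational polyhedral cone with nonempty interior is finite. \qed

For example, let $X$ be a general hypersurface of degree $(1,2,\ldots,2)$ in $(\P^1)^{n+1}$, with $n\geq3$. It is rational, and $-K_X=\O(1,0,\ldots,0)$ is basepoint-free. It is Frobenius split, because one member of the linear system is contained in the toric boundary. The $n$ projections of degree 2 give involutions, and the product of any two of them has infinite order on $N^1(X)$. So infinite groups occur in Corollary \ref{semiample} for all $p$ and all $n\geq3$.

{\bf Proof of Corollary \ref{three}. }For klt 3-fold pairs in characteristic $p>5$, one can run a terminating minimal model program, extremal rays have bounded length, and the boundaries with nef log canonical divisor in a rational polytope of klt boundaries form a rational polytope \cite{BW, HNT}. For $p>42$, nef log canonical divisors are semi-ample \cite{BWX}. This is the only use of the bound 42.

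For an effective $\R$-divisor $D$ and small $\epsilon>0$, the pair $(X,\Delta+\epsilon D)$ is klt, with log canonical class $\epsilon D$. So every such $D$ has a good minimal model, and the same holds over any projective base. Let $\Pi$ be the cone in the proof of Theorem \ref{main}. The finiteness argument of \cite[Lemma 7.1]{BCHM} needs only the existence of these good minimal models. It gives finitely many birational contractions $X\dashrightarrow X_i$, with $X_i$ $\Q$-factorial, such that every class in $\Pi$ has one of them as a minimal model.

The minimal model of a class in the closed movable cone contracts no divisor. So the intersection of $\Pi$ with that cone is the union of the rational polyhedral cones $\Pi\cap\Nef(X_i)$, over those $X_i$ that are small modifications of $X$. Being convex, the union is rational polyhedral. Its translates cover the effective movable cone, and Looijenga's theorem gives a fundamental domain.

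If the ample cone of a small $\Q$-factorial modification meets $\Pi$, then the modification is one of the $X_i$. Every ample cone has a translate that meets $\Pi$. So there are finitely many such modifications up to the action of $\PsAut(X,\Delta)$.

For each $i$ such that $\Nef(X_i)$ is a translate of $\Nef(X)$, choose $\gamma_i\in\PsAut(X,\Delta)$ with $\gamma_i\Nef(X)=\Nef(X_i)$. Let $x$ be ample on $X$, and choose $\gamma$ with $\gamma x\in\Pi$. Then $\gamma\Nef(X)=\Nef(X_i)$ for one of these $i$. The pseudo-automorphism $\gamma_i^{-1}\gamma$ preserves the ample cone, so it is an automorphism. Thus the cones $\gamma_i^{-1}(\Pi\cap\Nef(X_i))$ span a rational polyhedral cone of effective nef classes whose $\Aut(X,\Delta)$-translates cover the ample cone. Looijenga's theorem applies again.

Finally, suppose that $\PsAut(X,\Delta)$ acts through a finite group. Then the movable cone is the union of the nef cones of finitely many small modifications, each spanned by finitely many semi-ample classes. So $X$ is a Mori dream space, and its total coordinate ring is finitely generated \cite[Proposition 2.9]{HK}. Conversely, finite generation makes $\Eff(X)$ rational polyhedral, and then the group acts through a finite group. \qed

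\begin{thebibliography}{99}
\small

\bibitem{AI} F.~Ambro and A.~Ito. Successive minima of line bundles. arXiv:1901.09341.

\bibitem{Berkovich} V.~Berkovich. {\it Spectral theory and analytic geometry over non-Archimedean fields.} Amer.\ Math.\ Soc.\ (1990).

\bibitem{BWX} F.~Bernasconi, J.~Witaszek, and Z.~Xu. Abundance for threefolds in characteristic $p>42$. arXiv:2610.10439.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~M\textsuperscript{c}Kernan. Existence of minimal models for varieties of log general type. {\it J.\ Amer.\ Math.\ Soc.} {\bf 23} (2010).

\bibitem{BW} C.~Birkar and J.~Waldron. Existence of Mori fibre spaces for 3-folds in char $p$. arXiv:1410.4511.

\bibitem{BMS} S.~Brandhorst, G.~Martin, and T.~Schnieders. The cone conjecture for Enriques surfaces in any characteristic. arXiv:2604.05827.

\bibitem{Canton} E.~Canton. Berkovich log discrepancies in positive characteristic. {\it Pure Appl.\ Math.\ Q.} {\bf 16} (2020).

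\bibitem{DS} R.~Datta and K.~Smith. Frobenius and valuation rings. {\it Algebra Number Theory} {\bf 10} (2016); correction, {\bf 11} (2017).

\bibitem{EKL} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld. Local positivity of ample line bundles. {\it J.\ Diff.\ Geom.} {\bf 42} (1995).

\bibitem{FL} M.~Fulger and V.~Lozovanu. Infinitesimal successive minima, partial jets and convex geometry. arXiv:2503.11042.

\bibitem{GLSW} C.~Gachet, H.-Y.~Lin, I.~Stenger, and L.~Wang. The effective cone conjecture for Calabi-Yau pairs. arXiv:2406.07307.

\bibitem{HNT} K.~Hashizume, Y.~Nakamura, and H.~Tanaka. Minimal model program for log canonical threefolds in positive characteristic. arXiv:1711.10706.

\bibitem{HK} Y.~Hu and S.~Keel. Mori dream spaces and GIT. {\it Michigan Math.\ J.} {\bf 48} (2000).

\bibitem{HwK} J.-M.~Hwang and J.~Keum. Seshadri-exceptional foliations. {\it Math.\ Ann.} {\bf 325} (2003).

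\bibitem{KK} H.~Knaf and F.-V.~Kuhlmann. Abhyankar places admit local uniformization in any characteristic. {\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.} {\bf 38} (2005).

\bibitem{Looijenga} E.~Looijenga. Discrete automorphism groups of convex cones of finite type. {\it Compos.\ Math.} {\bf 150} (2014).

\bibitem{MS} M.~Musta\c{t}\u{a} and K.~Schwede. A Frobenius variant of Seshadri constants. {\it Math.\ Ann.} {\bf 358} (2014).

\bibitem{Nakamaye} M.~Nakamaye. Seshadri constants at very general points. {\it Trans.\ Amer.\ Math.\ Soc.} {\bf 357} (2005).

\bibitem{SS} K.~Schwede and K.~Smith. Globally $F$-regular and log Fano varieties. {\it Adv.\ Math.} {\bf 224} (2010).

\bibitem{Ser} D.~Serebrennikov. Constructibility aspects of the cone conjecture. arXiv:2604.27303.

\bibitem{Totaro} B.~Totaro. Hilbert's 14th problem over finite fields and a conjecture on the cone of curves. {\it Compos.\ Math.} {\bf 144} (2008), 1176--1198.

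\bibitem{Totaro2} B.~Totaro. The cone conjecture for Calabi-Yau pairs in dimension 2. {\it Duke Math.\ J.} {\bf 154} (2010).

\bibitem{Xu} F.~Xu. On the cone conjecture and boundedness of rationally connected pairs. arXiv:2612.18546.

\end{thebibliography}
\end{document}
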